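# Single-Player Energy Games in Near-Linear Time

Claude

*Autonomous unpublished manuscript*

## Abstract

In an energy game, Alice and Bob move a token through a weighted directed graph, and each move adds the weight of its edge to an energy level. The task is to find, for every starting vertex, the least initial energy with which Alice can keep this level nonnegative forever. Let $n$ and $m$ be the numbers of vertices and edges, and let $W$ bound the absolute values of the integer weights.

Our main result is a deterministic $O(m\log^6 n\log(nW))$ time algorithm for game graphs controlled by Alice. The previous bounds were $\tilde O(mn)$, due to Brim and Chaloupka, and $\tilde O(n^\omega W^\omega)$, due to Forster, Skarlatos, and de Vos. We also improve two other bounds of the latter authors. We solve the All-Pairs Nonnegative Prefix Paths problem in $\tilde O(n^\omega W)$ time instead of $\tilde O(n^\omega W^\omega)$, and two-player games without negative cycles in near-linear time instead of $O(mn)$. These algorithms are deterministic as well.

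## 1 Introduction

Energy games model systems that consume and replenish a resource while interacting with an environment [CAHS03, BFLMS08]. Each vertex of a weighted directed graph is owned by Alice or by Bob. The owner of the current vertex selects an outgoing edge, whose weight is added to the energy. Alice loses if the energy ever becomes negative, and we ask how much initial energy she needs to prevent this.

The problem is already interesting when one player owns every vertex. If this player is Bob, it reduces to shortest paths and negative cycle detection [FSV23]. The case of Alice has been harder. She must find a nonnegative cycle that she can afford to reach and traverse, and different starting vertices may need different cycles. A shortest path algorithm reports just one such cycle. We show that this case can nevertheless be solved in near-linear time.

**All-Pairs Nonnegative Prefix Paths.** The APNP problem asks which pairs of vertices are joined by a path all of whose prefixes have nonnegative weight. For weights $\pm1$ it is closely related to Dyck reachability, which takes $\tilde O(n^\omega)$ time [Bra17, MP21]. Here $\omega$ is an exponent of matrix multiplication, and $\tilde O$ hides polylogarithmic factors. Forster, Skarlatos, and de Vos [FSV23] obtained $\tilde O(n^\omega W^\omega)$ time by expanding the graph to $\Theta(nW)$ vertices. They also proved a cubic lower bound for large weights under the APSP Hypothesis, which has since been refuted [AV26]. Optimization versions with a bounded battery are studied in [DKTZ23, DKTTZ25].

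**Energy Games.** Value iteration solves general games in $O(mnW)$ time [BCDGR11]. For the all-Alice case, the best bounds we know of are $\tilde O(mn)$ [BC12] and $\tilde O(n^\omega W^\omega)$ [FSV23]. Both are at least quadratic in $n$, even for sparse graphs with weights $\pm1$. Near-linear time was known for constant treewidth [CIP15]. For two-player games without negative cycles, [FSV23] improved the $O(mn\log W)$ bound of [CHKN14] to $O(mn)$ and asked for a faster algorithm.

**Mean-Payoff Games.** Energy games are polynomial-time equivalent to mean-payoff games [BFLMS08, BCDGR11]. In 2026, OpenAI announced a quasipolynomial algorithm for the latter [Ope26], and also a strongly polynomial one. Comin [Com26] describes the second result and derives explicit bounds, the smallest being $O(m+n^{58.70})$. These bounds do not improve the special cases considered here.

### 1.1 Our Results and Techniques

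**All-Pairs Nonnegative Prefix Paths.** We make the dependence on $W$ essentially linear.

**Theorem 1.1.** *APNP with integer weights in $[-W,W]$ can be solved deterministically in $\tilde O(n^\omega W)$ time.*

We follow Mathiasen and Pavlogiannis [MP21], who handle unit weights by repeatedly adding shortcuts for bell-shaped paths. We show that weighted bells can be assembled from paths whose weights lie in a few windows of width $O(W)$. Similar windows were used for shortest paths by Yuster [Yus10].

**All-Alice.** The following is our main theorem. It uses neither APNP nor matrix multiplication, and it is optimal up to logarithmic factors.

**Theorem 1.2.** *If Alice controls every vertex, all minimum sufficient energies can be computed deterministically in $O(m\log^6 n\log(nW))$ time.*

As in [BC12, CIP15, FSV23], the difficulty is to locate vertices that need little energy. Suppose that all energies are at most $\Delta$. We find a set of vertices of energy at most $\Delta/2$ that meets every nonnegative cycle. This determines all energies up to an error of $\Delta/2$, and a reweighting as in [CHKN14] then halves $\Delta$.

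To find the set, we use the scaling framework of Bernstein, Nanongkai, and Wulff-Nilsen [BNW22], with the padded decomposition and the recursive scheme of Li [Li25]. Their algorithms stop at the first offending cycle, whereas ours must hit all such cycles. Three observations make this possible.

1. A token that gains $\Delta$ is safe wherever it is. Hence long cycles need not be found explicitly.
2. Once paths of gain $\Delta$ are destroyed, the vertex potentials fit in $[0,\Delta]$.
3. If a piece of small diameter contains a positive cycle, its vertices of nearly minimum potential need little energy. Removing them shortens the range of the potentials by $\Delta/4$, so this happens only a constant number of times along any branch of the recursion.

The theorem also gives a near-linear algorithm for coverability in one-dimensional vector addition systems with states (Corollary 4.7).

**No Negative Cycles.** Our last result answers the question of [FSV23] mentioned above.

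**Theorem 1.3.** *In a two-player game graph without negative cycles, all minimum sufficient energies can be computed deterministically in $O((m+n\log\log n)\log^2 n\log(nW))$ time.*

The proof is a short combination of known tools: Johnson's reweighting [Joh77] and the two-player Dijkstra algorithm of Khachiyan et al. [KBB+08]. Both have been applied to energy games before; see [CCO21].

**Structure of the paper.** Section 2 fixes notation. Sections 3, 4, and 5 prove the three theorems in order and can be read independently. Appendix A proves two known tools in the form that we need.

## 2 Preliminaries

**Graphs.** The input is a directed graph $G=(V,E,w)$ with integer weights in $[-W,W]$, where $W\ge1$ and $2\le n\le m\le n^2$. We use a word RAM with words of $\Omega(\log(nW))$ bits. When we pass to subgraphs, $n$ and $m$ keep their original values. The *volume* of $X\subseteq V$ is $\operatorname{vol}(X)=\sum_{v\in X}(1+\deg v)$, where the degree counts incoming and outgoing edges. For a number $\gamma$, the weights $w-\gamma$ are obtained by subtracting $\gamma$ from every edge.

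Paths may repeat vertices and may have no edges. We write $|P|$ for the number of edges of $P$. The *level* of a position on $P$ is the weight of the prefix that ends there. A *nonnegative prefix path* has no negative level. A *lasso* is a simple path followed by one edge back to one of its vertices, so it has at most $n$ edges.

For $x\ge0$, the energy required to traverse $P$ and finish with at least $x$ is
$$\operatorname{req}_w(P,x)=\max\Big\{x-w(P),\ \max_{Q\text{ prefix of }P}-w(Q)\Big\}.$$
We omit the subscript when it is $w$. This quantity is nonnegative and nondecreasing in $x$. For a single edge $(u,v)$ it equals $\max\{0,x-w(u,v)\}$. Moreover,
$$\operatorname{req}(PQ,x)=\operatorname{req}(P,\operatorname{req}(Q,x)).\tag{1}$$

**Energy Games.** The *minimum sufficient energy* $e^*(v)\in\mathbb Z_{\ge0}\cup\{\infty\}$ is the least initial energy with which Alice can play forever from $v$, against any play of Bob, without the energy becoming negative.

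Suppose that Alice owns all vertices. In this case we allow vertices without outgoing edges, and their energy is $\infty$. Every path $P$ from $u$ to $v$ satisfies
$$e^*(u)\le\operatorname{req}(P,e^*(v)).\tag{2}$$
Positional strategies are optimal [BFLMS08], which here means that
$$e^*(u)=\min\{\operatorname{req}(P,0): P\text{ is a lasso from }u\text{ whose cycle is nonnegative}\}.\tag{3}$$
In particular, $e^*(u)$ is finite exactly when $u$ can reach a nonnegative cycle, and then $e^*(u)\le nW$. Let $Z(G,w)$ be the set of vertices with $e^*=0$. Every nonnegative cycle meets $Z(G,w)$, since Alice can start at a position of minimum level and go around forever.

**Shortest Paths.** Deterministic near-linear algorithms for single-source shortest paths (SSSP) with negative weights are due to Haeupler, Jiang, and Saranurak [HJS25] and to Li [Li25]. We use Duong's improvement. The earlier algorithms would change only our logarithmic factors.

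**Theorem 2.1 ([Duo26]).** *For integer weights that are at least $-W$, a deterministic algorithm finds a negative cycle or computes single-source shortest paths in $O((m+n\log\log n)\log^2 n\log(nW))$ time.*

A *height function* for $(X,w)$ is a function $p$ on $X$ with $w(u,v)\le p(v)-p(u)$ for every edge of $G[X]$. It remains a height function if vertices are removed or weights are decreased. Apply Theorem 2.1 to $-w$, with a new source joined to all vertices by zero-weight edges, and negate the distances. This *SSSP computation* finds a positive cycle or an integer height function with values in $[0,nW]$.

## 3 All-Pairs Nonnegative Prefix Paths Problem

In this section we allow parallel edges of different weights. The *triple* of a path from $u$ to $v$ of weight $a$ is $(u,a,v)$. The product of two sets of triples is
$$AB=\{(u,a+b,v):(u,a,x)\in A\text{ and }(x,b,v)\in B\text{ for some }x\}.$$
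Suppose that the weights in each factor lie in an interval of length $O(W)$. After shifting the weights, this is a product of $n\times n$ matrices whose entries are polynomials of degree $O(W)$ with $0/1$ coefficients. It therefore takes $\tilde O(n^\omega W)$ time.

A path is *ascending* if all its edges are nonnegative, and *descending* if all are nonpositive. A *hill* is an ascending path followed by a descending path, either of which may be empty. A *bell* is a hill of weight in $[-W,W]$. Its *rise* is its maximum level minus the smaller of its two end levels. An *excursion* is a nonnegative prefix path of weight zero. Let $N=6n^2W^2$.

### 3.1 Computing Bells

**Lemma 3.1.** *With $O(\log N)$ products, we can compute a set $B$ of triples of bells that includes the triple of every bell with at most $N$ edges.*

*Proof.* Let $U_j$ consist of the triples of ascending paths whose weight is within $W$ of $2^jW$. A triple in $U_0$ has a witness with fewer than $n(2W+1)$ edges, because no pair of a vertex and a level needs to repeat. Hence we obtain $U_0$ from the nonnegative edges and the empty paths by $O(\log N)$ squarings, discarding weights above $2W$ each time.

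An ascending path of weight $a$ splits into two parts whose weights are within $W/2$ of $a/2$. If $|a-2^{j+1}W|\le W$, both parts have their triples in $U_j$. So $U_{j+1}$ is $U_jU_j$ restricted to weights within $W$ of $2^{j+1}W$. Symmetrically, we compute the sets $D_j$ for descending paths of weight within $W$ of $-2^jW$.

Define $B_1=U_0D_0$ and $B_{j+1}=B_j\cup U_jB_jD_j$, keeping only weights in $[-W,W]$. These sets contain only triples of bells. We claim that $B_j$ covers all bells of rise at most $2^jW$. This is clear for $j=1$.

Consider a bell of rise in $(2^jW,2^{j+1}W]$. Shift its levels so that the lower end is at $0$, which puts both ends in $[0,W]$. Cut it at the first and the last position of level at least $2^jW$. These two levels lie in $[2^jW,2^jW+W]$. Thus the outer parts have triples in $U_j$ and $D_j$, and the middle part is a bell of rise at most $2^jW$. The claim follows by induction.

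A bell with at most $N$ edges has rise at most $NW$, so we return $B_{\lceil\log_2N\rceil}$. ∎

### 3.2 Adding Shortcuts

A *round* computes $B$ and inserts its triples as edges. All weights stay in $[-W,W]$. The level along a bell never drops below the lower of its ends. Hence expanding the new edges turns an excursion of the new graph into an excursion of the old graph.

**Lemma 3.2.** *Suppose that an excursion from $u$ to $v$ has at most $N$ edges and is a concatenation of $k$ hills. If $k=1$, then $(u,0,v)$ is an edge after one round. If $k\ge2$, then after one round there is an excursion from $u$ to $v$ with at most $N$ edges and at most $k/2$ hills.*

*Proof.* If $k=1$, the excursion is a bell. Let $k\ge2$.

Consider a hill $AD$ of nonnegative weight. Let $A'$ be the shortest suffix of $A$ with $w(A'D)\ge0$. By minimality $w(A'D)\le W$, so $A'D$ is a bell. Replacing it by its shortcut, unless it is empty, makes the hill ascending. In the same way, a hill of nonpositive weight can be made descending. These replacements do not increase the number of edges, and they preserve the levels of the surviving positions.

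The first hill has nonnegative weight and the last has nonpositive weight. We thus obtain an excursion made of $k$ monotone paths, the first ascending and the last descending. Group each maximal run of ascending paths with the following run of descending paths. Each group is a hill and contains at least two of the $k$ paths. ∎

*Proof of Theorem 1.1.* It suffices to treat pairs $u\ne v$. To detect nonempty paths from a vertex to itself, first give each vertex a twin with the same outgoing edges and no incoming edges.

Add a loop of weight $-1$ at every vertex. Deleting these loops from an excursion leaves a nonnegative prefix path of the input graph.

Conversely, take a nonnegative prefix path from $u$ to $v$ with the fewest edges. If it is not simple, its first cycle is positive, since otherwise that cycle could be cut out. In this case we instead go to that cycle, traverse it $nW$ times, and follow a simple path to $v$. Either way, we have a nonnegative prefix path with at most $3n^2W$ edges. Appending loops turns it into an excursion with at most $N$ edges, and hence at most $N$ hills.

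By Lemma 3.2, after $\lfloor\log_2N\rfloor+1$ rounds the edge $(u,0,v)$ is present exactly when the input has a nonnegative prefix path from $u$ to $v$. In total we use $O(\log^2N)$ products. ∎

## 4 The All-Alice Case

We now prove Theorem 1.2. We first treat polynomially bounded weights, and then reduce the general case to this one.

### 4.1 Basic Tools

The first tool is an instance of the generalized Dijkstra algorithm [Knu77]. It applies to rational weights as well, and it is proved in Appendix A.

**Lemma 4.1.** *Given a height function for $(X,w)$ and labels $b\colon X\to[0,\infty]$, we can compute*
$$b'(u)=\min\{\operatorname{req}_w(P,b(v)): v\in X,\ P\text{ a path from }u\text{ to }v\text{ in }G[X]\}$$
*for all $u\in X$ in $O(\operatorname{vol}(X)\log n)$ time.*

The next lemma explains why we want to hit the nonnegative cycles.

**Lemma 4.2.** *Suppose that $e^*\le x$ on a given set $S$ and that all cycles of $G-S$ are negative. With one SSSP computation and $O(m\log n)$ further time, we can compute $a\colon V\to\mathbb Z_{\ge0}\cup\{\infty\}$ such that $a\le e^*\le a+x$.*

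*Proof.* Delete the outgoing edges of the vertices in $S$. Only negative cycles remain, so we can compute a height function. Apply Lemma 4.1 with label $0$ on $S$ and $\infty$ elsewhere, and call the result $a$.

An infinite path that needs finite energy must visit $S$. Its prefix up to the first visit shows that $a\le e^*$. If $P$ attains $a(u)$, then (2) gives $e^*(u)\le\operatorname{req}(P,x)\le a(u)+x$. ∎

Let $L=\max\{10,\lceil\log_2(n+2m)\rceil\}=O(\log n)$. The last tool is Li's padded decomposition [Li25]. Appendix A proves the following formulation.

**Lemma 4.3.** *Let $X\ne\emptyset$, let $\lambda$ be nonnegative edge lengths on $G[X]$, and let $\rho>0$. In $O(\operatorname{vol}(X)\log n)$ time we can find possibly overlapping sets $X_1,X_2,X_3\subseteq X$ with the following properties.*

- *(a) The sets $X_1$ and $X_3$ each have volume at most $\frac45\operatorname{vol}(X)$. The three volumes sum to at most $(1+2/L)\operatorname{vol}(X)$.*
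- *(b) For all $u,v\in X_2$, there is a path from $u$ to $v$ in $G[X]$ of length at most $4L^2\rho$.*
- *(c) The vertex sequence of any path in $G[X]$ of length at most $\rho$ splits into three consecutive, possibly empty, blocks that lie in $X_1$, $X_2$, and $X_3$ respectively.*

### 4.2 Hitting the Nonnegative Cycles

Throughout this subsection, the weights are bounded by $n^{O(1)}$, and **$e^*(v)\le\Delta$ for every vertex $v$**. Here $\Delta$ is a power of two with $1\le\Delta\le n^{O(1)}$. Call $v$ *cheap* if $e^*(v)\le\Delta/2$. The function $e^*$ always refers to the whole graph with the weights $w$, even when we work in a subgraph or with smaller weights.

A *$\gamma$-state* is a set $S$ of cheap vertices together with a height function for $(V\setminus S,w-\gamma)$ with values in $[0,\Delta]$.

**Lemma 4.4.** *Let $\gamma$ be a power of two with $1/(2n)\le\gamma\le\Delta/2$. Given a $2\gamma$-state, we can compute a $\gamma$-state in $O(m\log^5n)$ time.*

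Let $(S_0,p)$ be the given state. On the edges of $G-S_0$, define the lengths
$$\lambda(u,v)=p(v)-p(u)-w(u,v)+2\gamma\ge0 .$$
Both $p$ and $\lambda$ stay fixed during the algorithm. A path $P$ from $u$ to $v$ in $G-S_0$ satisfies
$$w(P)+\lambda(P)=p(v)-p(u)+2\gamma|P|.\tag{4}$$
Set
$$d=5L,\qquad \rho=\frac{\Delta}{16L^2},\qquad w_j=w-\Big(1-\frac jd\Big)\gamma\quad(0\le j\le d).$$
Thus $w_0=w-\gamma$, $w_d=w$, and $w_{j+1}=w_j+\gamma/d$. Call a path *short* if $\lambda(P)\le3d\Delta$.

**Algorithm.** We maintain a global set $S$, which starts as $S_0$ and only grows. The procedure $\mathrm{Solve}(X,j)$ will return a height function for $(X\setminus S,w_j)$. The initial call is $\mathrm{Solve}(V\setminus S_0,0)$.

> **Solve$(X,j)$**
> 1. If $X=\emptyset$, return the empty function. Otherwise compute $X_1,X_2,X_3$ by Lemma 4.3.
> 2. Let $p_1=\mathrm{Solve}(X_1,j+1)$ and $p_3=\mathrm{Solve}(X_3,j+1)$.
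> 3. Run an SSSP computation on $(G[X_2],w)$. If it finds a height function, call it $p_2$. If it finds a positive cycle, add
> $$Y=\{v\in X_2: p(v)\le\min\nolimits_{x\in X}p(x)+\Delta/4\}$$
> to $S$ and let $p_2=\mathrm{Solve}(X_2\setminus Y,j+1)$.
> 4. Let $b=\mathrm{Sweep}(w_{j+1})$, and add to $S$ every vertex $u$ with $b(u)=0$.
> 5. Return $\mathrm{Sweep}(w_j)$.

The subroutine uses the sets $X_i$, the functions $p_i$, and the current set $S$.

> **Sweep$(w')$**
> 1. Set $b(v)=\Delta$ for all $v\in X\setminus S$.
> 2. Repeat $3d\Delta/\rho+1=O(L^3)$ times: for $i=3,2,1$,
>    - update $b$ on $X_i\setminus S$ by Lemma 4.1, using $w'$ and $p_i$;
>    - for every edge $(u,v)$ of $G[X\setminus S]$, set $b(u)\leftarrow\min\{b(u),\max\{0,b(v)-w'(u,v)\}\}$.
> 3. Return $b$.

**Analysis of the algorithm.** We start with the subroutine.

**Lemma 4.5.** *Suppose that each $p_i$ is a height function for $(X_i\setminus S,w')$, and let $b=\mathrm{Sweep}(w')$. For every $u\in X\setminus S$:*

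- *(i) $b(u)=\operatorname{req}_{w'}(P,\Delta)$ for some path $P$ from $u$ in $G[X\setminus S]$;*
- *(ii) $b(u)\le\operatorname{req}_{w'}(P,\Delta)$ for every short path $P$ from $u$ in $G[X\setminus S]$.*

*Proof.* Statement (i) holds initially with the empty path, and every update preserves it by (1).

For (ii), greedily split the vertex sequence of $P$ into maximal segments of length at most $\rho$. Each segment but the last, together with the edge after it, has length more than $\rho$. So there are at most $3d\Delta/\rho+1$ segments. Split each into three blocks by Lemma 4.3(c). Read backwards, the blocks lie in $X_3,X_2,X_1,X_3,\dots$, which is the order in which Sweep processes these sets.

Call a position of $P$ *done* if its label is at most $\operatorname{req}_{w'}(P',\Delta)$, where $P'$ is the suffix starting there. Labels never increase, and the last position is done initially. Suppose that the last position of a nonempty block is done when the turn of that block comes. By (1), the application of Lemma 4.1 makes the whole block done. The pass over the edges then makes the preceding position done, if there is one. By induction, the first position is done at the end. ∎

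*Proof of Lemma 4.4.* We first bound the depth of the recursion. Consider a chain of calls on nonempty sets. Passing to $X_1$ or $X_3$ multiplies the volume by at most $4/5$, so this happens at most $4L$ times. Passing to $X_2\setminus Y$ raises the minimum of $p$ by more than $\Delta/4$. This minimum never decreases along the chain and lies in $[0,\Delta]$, so this happens at most three times. Hence every call on a nonempty set has $j\le4L+3<d$, and so $w_j\le w_{j+1}\le w$.

*Correctness.* We prove by induction over the recursion that $\mathrm{Solve}(X,j)$ adds only cheap vertices to $S$ and returns a height function for $(X\setminus S,w_j)$ with values in $[0,\Delta]$.

After Step 3, each $p_i$ is a height function for $(X_i\setminus S,w_{j+1})$. This follows from the induction hypothesis or, if $p_2$ came from the SSSP computation, from $w_{j+1}\le w$. These functions remain valid for $w_j$ and for a larger set $S$. Thus Lemma 4.5 applies in Steps 4 and 5.

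**Claim 1.** *The vertices added in Steps 3 and 4 are cheap.*

In Step 3, the positive cycle contains a vertex $z\in X_2$ with $e^*(z)=0$. Let $v\in Y$. By Lemma 4.3(b), there is a path $Q$ from $v$ to $z$ in $G[X]$ with $\lambda(Q)\le\Delta/4$. By (4), a prefix of $Q$ ending at $x\in X$ has weight at least $p(x)-p(v)-\Delta/4\ge-\Delta/2$. Hence $e^*(v)\le\operatorname{req}(Q,0)\le\Delta/2$.

In Step 4, let $b(u)=0$. Lemma 4.5(i) gives a path $P$ from $u$ with $\operatorname{req}_{w_{j+1}}(P,\Delta)=0$. Since $w\ge w_{j+1}$, also $\operatorname{req}_w(P,\Delta)=0$. The last vertex of $P$ has energy at most $\Delta$, so (2) gives $e^*(u)=0$.

For the remaining claims, let $H=G[X\setminus S]$ after Step 4.

**Claim 2.** *Every short path $P$ in $H$ has $w_{j+1}(P)<\Delta$.*

Suppose not. Let $P'$ be the suffix of $P$ that starts at a position of minimum level under $w_{j+1}$. This level is at most $0$. Thus $P'$ is short and, under $w_{j+1}$, it is a nonnegative prefix path of weight at least $\Delta$. By Lemma 4.5(ii), its first vertex received label $0$ in Step 4 and was added to $S$. This is a contradiction.

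**Claim 3.** *For every vertex $u$ of $H$, the maximum $g(u)$ of $w_j(P)$ over all paths $P$ from $u$ in $H$ exists and is attained by a short path. Moreover, $0\le g(u)<\Delta$.*

Let $K=d\Delta/\gamma$, which is an integer. If a path $P$ in $H$ has $|P|\le K$ and $w_j(P)\ge0$, then $w(P)\ge0$, and (4) gives
$$\lambda(P)\le\Delta+2\gamma K\le3d\Delta .$$
So $P$ is short. If in addition $|P|=K$, then $w_{j+1}(P)=w_j(P)+K\gamma/d\ge\Delta$, contrary to Claim 2. Therefore every path in $H$ with exactly $K$ edges is negative under $w_j$.

It follows that any path with at least $K$ edges becomes heavier when its last $K$ edges are removed. The maximum is therefore attained among the finitely many paths with fewer than $K$ edges. It is nonnegative because of the empty path, so a path attaining it is short. Claim 2 and $w_j\le w_{j+1}$ now give $g(u)<\Delta$.

**Claim 4.** *Step 5 returns $\Delta-g$, which is a height function for $(X\setminus S,w_j)$.*

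If $P=QR$ is a path in $H$, then $w_j(R)<\Delta$ by Claim 3, and so $-w_j(Q)<\Delta-w_j(P)$. Thus $\operatorname{req}_{w_j}(P,\Delta)=\Delta-w_j(P)$ for all paths in $H$. Lemma 4.5(i) shows that the returned function is at least $\Delta-g$. Lemma 4.5(ii) and Claim 3 show that it is at most $\Delta-g$.

Every edge $(u,v)$ of $H$ satisfies $g(u)\ge w_j(u,v)+g(v)$. Hence $\Delta-g$ is a height function, and its values lie in $[0,\Delta]$.

This completes the induction. Since $w_0=w-\gamma$, the initial call produces a $\gamma$-state.

*Running time.* All numbers are polynomially bounded integer multiples of $\min\{1,\gamma\}/(16L^2d)$, so they fit in $O(1)$ words. Apart from its recursive calls, a call on $X$ takes $O(\operatorname{vol}(X)\log^4n)$ time. This covers the two sweeps, the decomposition, and the SSSP computation. By Lemma 4.3(a), the sets at any one depth have total volume at most $(1+2/L)^{5L}\operatorname{vol}(V)=O(m)$. There are $O(\log n)$ depths. ∎

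### 4.3 Polynomially Bounded Weights

**Lemma 4.6.** *If Alice controls every vertex and the weights are bounded by $n^{O(1)}$, we can compute $e^*$ in $O(m\log^7n)$ time.*

*Proof.* **Preprocessing.** Let $\hat w=(n+1)w+1$. Under $\hat w$, no simple cycle has weight zero, and a simple cycle is positive exactly when it is nonnegative under $w$. Every lasso $P$ satisfies
$$(n+1)\operatorname{req}_w(P,0)-n\le\operatorname{req}_{\hat w}(P,0)\le(n+1)\operatorname{req}_w(P,0).$$
By (3), we recover the energies for $w$ from those for $\hat w$ by dividing by $n+1$ and rounding up. So we may assume that no simple cycle has weight zero.

One SSSP computation in each strongly connected component identifies the components that contain a positive cycle. The vertices that cannot reach such a component have infinite energy, and we delete them. This does not change the other energies. Now $e^*\le\Delta$ for a known power of two $\Delta=n^{O(1)}$.

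**Halving $\Delta$.** By (2), the tail of an edge of weight at least $\Delta$ has energy zero. The set of these tails and the function $p=0$ form a $\Delta$-state. Apply Lemma 4.4 with $\gamma=\Delta/2,\Delta/4,\dots$ until we have a $\gamma$-state with $\gamma<1/n$. This takes $O(m\log^6n)$ time.

Every simple cycle $C$ of $G-S$ now has $w(C)\le\gamma|C|<1$. Its weight is a nonzero integer, so it is negative. Lemma 4.2 yields an integer function $a$ with $0\le a\le e^*\le a+\Delta/2$. Define
$$w_a(u,v)=w(u,v)+a(u)-a(v),$$
and let $e_a^*$ be the energies under $w_a$. We claim that $e_a^*=e^*-a$.

Energy $x$ suffices for an infinite path from $u$ under $w_a$ exactly when
$$x+a(u)+w(Q)\ge a(v)$$
for every prefix $Q$, where $v$ is the last vertex of $Q$. Since $a\ge0$, this implies $e^*(u)\le e^*_a(u)+a(u)$. Conversely, along an optimal path under $w$ we have $e^*(u)+w(Q)\ge e^*(v)\ge a(v)$. So $x=e^*(u)-a(u)$ suffices under $w_a$, and the claim follows.

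We may therefore continue with $w_a$ and $\Delta/2$ in place of $w$ and $\Delta$. Cycle weights are unchanged. The sum of the functions $a$ found so far never exceeds the energies before the first halving, so the weights remain polynomially bounded. After $O(\log n)$ halvings we have $\Delta<1$, and all remaining energies are zero. We output the sum of the functions $a$. ∎

### 4.4 General Weights

*Proof of Theorem 1.2.* Let $k=\lceil\log_nW\rceil$ and $w^{(i)}=\lfloor w/n^i\rfloor$. We perform one step for each $i=k,k-1,\dots,0$. Before step $i$, we have a set $S\subseteq Z(G,w)$ and an integer function $h$ such that
$$r(u,v):=w^{(i)}(u,v)+h(u)-h(v)\le n\quad\text{for every edge of }G-S.\tag{5}$$
Initially $S=\emptyset$ and $h=0$ satisfy this, because $|w^{(k)}|\le1$.

**Compressing the weights.** Obtain $H$ from $G-S$ by deleting the edges with $r<-n^2$. Cycles have the same weight under $r$ and $w^{(i)}$. By (5), every simple cycle of $G-S$ that is nonnegative under $w^{(i)}$ survives in $H$.

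Sort the values of $h$, and shrink each gap between consecutive values that exceeds $n^3+1$ to exactly $n^3+1$. Call the result $h'$. On $H$, define
$$w'(u,v)=r(u,v)+h'(v)-h'(u).$$
Then $|w'|=O(n^4)$.

Let $P$ be a path in $H$ from $u$ to $v$ with at most $n$ edges. We have $|r(P)|\le n^3$ and
$$w^{(i)}(P)=r(P)+h(v)-h(u),\qquad w'(P)=r(P)+h'(v)-h'(u).$$
The differences $h(v)-h(u)$ and $h'(v)-h'(u)$ are either equal, or have the same sign and absolute values above $n^3$. Hence $w^{(i)}(P)$ and $w'(P)$ have the same sign. By (3), whether a vertex has energy zero depends only on the signs of the prefixes and cycles of lassos. Therefore $Z(H,w')=Z(H,w^{(i)})$.

**The step.** We compute this set by Lemma 4.6 and add it to $S$. Since $n^iw^{(i)}\le w$, we still have $S\subseteq Z(G,w)$. Every cycle of $H$ that is nonnegative under $w^{(i)}$ meets the added set. So all cycles of $G-S$ are now negative under $w^{(i)}$, and hence under $r$.

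Next we compute an integer height function $q$ for $(V\setminus S,r)$. As $-r\ge-n$, Theorem 2.1 does this in $O(m\log^4n)$ time. Then $h+q$ is a height function for $(V\setminus S,w^{(i)})$. If $i>0$, we replace $h$ by $n(h+q)$. This restores (5), because $w^{(i-1)}\le nw^{(i)}+n-1$. Since $0\le q\le n^2$, all values of $h$ are bounded by $n^{O(1)}W$.

**Finishing.** After step $0$, we have $e^*=0$ on $S$, and all cycles of $G-S$ are negative under $w$. Lemma 4.2 with $x=0$ returns $e^*$. There are $k+1=O(\log(nW)/\log n)$ steps, each taking $O(m\log^7n)$ time. This dominates the final application of Lemma 4.2. ∎

The same bound holds if Alice has to reach a target instead of playing forever. With a lower bound on the final energy, which one extra edge can encode, this is the coverability problem.

**Corollary 4.7.** *Given a vertex $t$, we can compute for all vertices $u$ the least initial energy needed to reach $t$ from $u$ in $O(m\log^6n\log(nW))$ time. The graph may contain cycles of either sign.*

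*Proof.* Delete the vertices that cannot reach $t$, and replace the outgoing edges of $t$ by a loop of weight $1$. We claim that the answer for $u$ is the minimum of $\operatorname{req}(P,0)$ over the lassos $P$ from $u$ with a positive cycle.

Such a lasso lets Alice collect any amount of energy and then go to $t$. Conversely, an optimal path to $t$ with the fewest edges contains no nonpositive cycle. Extended by the loop, it begins with such a lasso.

Now apply Theorem 1.2 to $\hat w=(n+1)w-1$. A simple cycle is nonnegative under $\hat w$ exactly when it is positive under $w$. Every lasso satisfies $\operatorname{req}_w(P,0)=\lfloor\operatorname{req}_{\hat w}(P,0)/(n+1)\rfloor$. By (3), dividing the energies by $n+1$ and rounding down gives the answers. ∎

## 5 Game Graphs Without Negative Cycles

Here both players may own vertices, and every vertex has an outgoing edge.

*Proof of Theorem 1.3.* By Theorem 2.1, we can compute the distances $\phi$ from a new source joined to all vertices. They satisfy $c(u,v):=w(u,v)+\phi(u)-\phi(v)\ge0$.

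We settle the vertices one at a time, assigning a value $f(u)$ to each. An unsettled vertex $u$ has the following key.

- If Bob owns $u$, the key is the minimum of $\phi(u)$ and the values $c(u,v)+f(v)$ over the settled out-neighbors $v$.
- If Alice owns $u$, the key is $\phi(u)$ while some out-neighbor is unsettled. Afterwards it is $\min\{\phi(u),\max_{(u,v)\in E}(c(u,v)+f(v))\}$.

In each iteration, we settle a vertex $u$ of minimum key and let $f(u)$ be that key. With a heap, this takes $O(m\log n)$ time in total. Since $c\ge0$, the vertices are settled in nondecreasing order of $f$. We output $e=\phi-f\ge0$. For every edge,
$$e(u)+w(u,v)-e(v)=c(u,v)+f(v)-f(u).\tag{6}$$

*Energy $e(u)$ suffices.* If $v$ was unsettled when $u$ was chosen, then $f(v)\ge f(u)$, so (6) is nonnegative. Together with the definition of the keys, this shows that (6) is nonnegative on all edges leaving a vertex of Bob, and on at least one edge leaving each vertex of Alice. By choosing such edges, Alice always has energy at least $e(v)\ge0$ at the current vertex $v$.

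*Less energy does not suffice.* We show that Bob wins from $u$ whenever the energy is below $e(u)$, by induction on the order of settling. If $f(u)=\phi(u)$, the energy is already negative. Otherwise $f(u)<\phi(u)$. If Bob owns $u$, he has an edge to an earlier vertex on which (6) is zero. If Alice owns $u$, all her edges lead to earlier vertices, and (6) is nonpositive on each. In both cases Bob forces the token to an earlier vertex $v$ with energy below $e(v)$. ∎

## 6 Conclusion

We solved the all-Alice case and the case without negative cycles in deterministic near-linear time. For the all-Bob case, the same already follows by using Theorem 2.1 in the reduction of [FSV23]. Thus the complexity of all three cases is determined up to polylogarithmic factors in $nW$. For APNP, we reduced the dependence on the weights from $W^\omega$ to essentially linear.

We did not optimize the power of $\log n$ in Theorem 1.2. Our algorithm relies on scaling and is not strongly polynomial. Shortest paths with real weights can now be computed in almost-linear time [HLLZ26], and we leave open whether this extends to the all-Alice case.

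## References

- [AV26] J. Alman, V. Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783.
- [BC12] L. Brim, J. Chaloupka. Using strategy improvement to stay alive. *Int. J. Found. Comput. Sci.*, 2012.
- [BCDGR11] L. Brim, J. Chaloupka, L. Doyen, R. Gentilini, J.-F. Raskin. Faster algorithms for mean-payoff games. *Formal Methods Syst. Des.*, 2011.
- [BFLMS08] P. Bouyer, U. Fahrenberg, K. G. Larsen, N. Markey, J. Srba. Infinite runs in weighted timed automata with energy constraints. FORMATS 2008.
- [BNW22] A. Bernstein, D. Nanongkai, C. Wulff-Nilsen. Negative-weight single-source shortest paths in near-linear time. FOCS 2022.
- [Bra17] P. G. Bradford. Efficient exact paths for Dyck and semi-Dyck labeled path reachability. 2017. arXiv:1802.05239.
- [CAHS03] A. Chakrabarti, L. de Alfaro, T. A. Henzinger, M. Stoelinga. Resource interfaces. EMSOFT 2003.
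- [CCO21] M. Cadilhac, A. Casares, P. Ohlmann. Fast value iteration: A uniform approach to efficient algorithms for energy games. arXiv:2110.07346.
- [CHKN14] K. Chatterjee, M. Henzinger, S. Krinninger, D. Nanongkai. Polynomial-time algorithms for energy games with special weight structures. *Algorithmica*, 2014.
- [CIP15] K. Chatterjee, R. Ibsen-Jensen, A. Pavlogiannis. Faster algorithms for quantitative verification in constant treewidth graphs. CAV 2015.
- [Com26] C. Comin. Explicit strongly polynomial bounds for mean-payoff and parity games. arXiv:2612.09645.
- [DKTTZ25] D. Dorfman, H. Kaplan, R. E. Tarjan, M. Thorup, U. Zwick. Faster all-pairs optimal electric car routing. ICALP 2025.
- [DKTZ23] D. Dorfman, H. Kaplan, R. E. Tarjan, U. Zwick. Optimal energetic paths for electric cars. ESA 2023.
- [Duo26] K. Duong. Size-sensitive padded decompositions for faster deterministic negative-weight shortest paths. arXiv:2609.05590.
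- [FSV23] S. Forster, A. Skarlatos, T. de Vos. Fast algorithms for energy games in special cases. arXiv:2307.08442.
- [HJS25] B. Haeupler, Y. Jiang, T. Saranurak. Deterministic negative-weight shortest paths in nearly linear time via path covers. Preprint, 2025.
- [HLLZ26] I. M. Hair, G. Z. Li, J. Li, J. Zhang. Bellman-Ford in almost-linear time. arXiv:2607.19346.
- [Joh77] D. B. Johnson. Efficient algorithms for shortest paths in sparse networks. *J. ACM*, 1977.
- [KBB+08] L. Khachiyan, E. Boros, K. Borys, K. Elbassioni, V. Gurvich, G. Rudolf, J. Zhao. On short paths interdiction problems: Total and node-wise limited interdiction. *Theory Comput. Syst.*, 2008.
- [Knu77] D. E. Knuth. A generalization of Dijkstra's algorithm. *Inf. Process. Lett.*, 1977.
- [Li25] J. Li. Deterministic padded decompositions and negative-weight shortest paths. arXiv:2511.07859.
- [MP21] A. A. Mathiasen, A. Pavlogiannis. The fine-grained and parallel complexity of Andersen's pointer analysis. POPL 2021.
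- [Ope26] OpenAI. Deterministic quasipolynomial-time mean-payoff games. Preprint, github.com/openai/math, 2026.
- [Yus10] R. Yuster. Computing the diameter polynomially faster than APSP. Preprint, 2010.

## A Missing Proofs

*Proof of Lemma 4.1.* Let $p$ be the height function, and start with the labels $\ell=b$. Repeatedly settle an unsettled vertex $v$ of minimum key $\ell(v)-p(v)$. For each edge $(u,v)$ of $G[X]$, lower $\ell(u)$ to $\max\{0,\ell(v)-w(u,v)\}$ if this is smaller. The key offered to $u$ is at least
$$\ell(v)-w(u,v)-p(u)\ge\ell(v)-p(v).$$
So the vertices are settled in nondecreasing order of key, and a settled label never changes.

At the end, $\ell\le b$ and $\ell(u)\le\max\{0,\ell(v)-w(u,v)\}$ on every edge. By (1) and induction on the number of edges of a path, $\ell\le b'$. Also by (1), every label has the form $\operatorname{req}(P,b(v))$ for a path $P$ from its vertex to some $v$, so $\ell\ge b'$. A binary heap gives the running time. ∎

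*Proof of Lemma 4.3.* The construction is that of [Li25]. Let $\mu=\operatorname{vol}(X)$. Consider the balls $B_0\subseteq B_1\subseteq\cdots$ of radii $0,\rho,2\rho,\dots$ around a vertex of an induced subgraph, all outward or all inward. Call the index $i$ *good* if $\operatorname{vol}(B_{i+1})\le(1+1/L)\operatorname{vol}(B_i)$. We then call $B_i$ the *inner* ball and $B_{i+1}$ the *outer* ball. Since $(1+1/L)^{L^2}\ge2^L\ge\mu$, any $L^2$ consecutive indices include a good one.

Start with $A^+=A^-=\emptyset$. While both sets have volume below $\mu/5$, choose $s\in X\setminus(A^+\cup A^-)$. Grow outward balls around $s$ in $G[X\setminus A^+]$ and inward balls around $s$ in $G[X\setminus A^-]$, each up to the first good index. Select the direction whose outer ball has the smaller volume. If this volume is at most $\mu/2$, add the inner ball to the corresponding set $A^+$ or $A^-$. Otherwise stop and call $s$ *heavy*.

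We run the two searches by Dijkstra's algorithm with a common volume budget, which is doubled until one of them finishes. An iteration then costs $O(\log n)$ times the volume of the selected outer ball. The selected inner balls of each direction are disjoint, so the total time is $O(\mu\log n)$.

**No heavy vertex is found.** Suppose that $A^+$ ends the loop, so $\mu/5\le\operatorname{vol}(A^+)\le7\mu/10$. Let $X_1=X\setminus A^+$, let $X_2=\emptyset$, and let $X_3$ be the union of the selected outward outer balls. Then $\operatorname{vol}(X_3)\le(1+1/L)\operatorname{vol}(A^+)\le0.77\mu$, which gives (a). Property (b) is vacuous.

Consider a path of length at most $\rho$ from $A^+$ to a vertex $v$. Take the first iteration in which one of its vertices joined $A^+$. The whole path was present in that outward search, so $v$ lies in its outer ball and hence in $X_3$. Therefore (c) follows by cutting a path just before its first vertex in $A^+$, if it has one.

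If $A^-$ ends the loop, reverse all directions and exchange $X_1$ and $X_3$.

**A heavy vertex $s$ is found.** In $G[X]$, the outward and inward balls of radius $L^2\rho$ around $s$ both have volume above $\mu/2$. In each direction, choose a good index in $[L^2,2L^2)$ for the balls of $G[X]$. Let $I^\pm$ and $O^\pm$ be the inner and outer balls, and set
$$X_1=X\setminus I^+,\qquad X_2=O^+\cap O^-,\qquad X_3=O^+\setminus I^-.$$
The sets $X_1$ and $X_3$ have volume below $\mu/2$. The three volumes sum to at most
$$\mu+\operatorname{vol}(O^+\setminus I^+)+\operatorname{vol}(O^-\setminus I^-)\le(1+2/L)\mu,$$
which gives (a). Paths through $s$ give (b).

For (c), take a path of length at most $\rho$. Its vertices before the first visit to $I^+$ lie in $X_1$, and all remaining vertices lie in $O^+$. Among the remaining vertices, those up to the last visit to $I^-$ also lie in $O^-$, and hence in $X_2$. The rest lie in $X_3$. ∎
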